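# Subspace clustering without an affinity condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of sorting unlabeled points that come from $L$ unknown subspaces of $\mathbb R^n$ and from a background of outliers. The known efficient methods need the subspaces to be far apart or generic, or to have special dimensions. We show that these conditions can all be dropped. In the semi-random model of Soltanolkotabi and Candès, suppose each subspace carries a fraction at least $w$ of the data. Then all subspaces and all labels can be recovered exactly with $\mathrm{poly}(n)\exp(\mathrm{polylog}(1/w))$ points and operations, whatever the dimensions and the angles. The best earlier bounds for arbitrary subspaces were at least exponential in $1/w$. The result extends to anisotropic points and to outliers from any mixture of centered Gaussians with bounded covariances. In that generality we prove that no statistical query algorithm has polynomial complexity. The method also learns every well-conditioned mixture of centered Gaussians in quasi-polynomial time. The main tool is a smooth reweighting of the data that isolates the neighborhood of one component and keeps even Hermite moments almost nonnegative.

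## 1. Introduction

### 1.1. Motivation

Point trajectories in a video and images of faces under changing light are both well described by a union of linear subspaces. Subspace clustering is the task of finding these subspaces from unlabeled points.

Soltanolkotabi and Candès [20] set up the framework in which most of the theory has since been done. In their *semi-random model* the subspaces are arbitrary and the points are random on each. They measure the closeness of two subspaces with projectors $P_k,P_\ell$ by the affinity $\|P_kP_\ell\|_F$. They prove that sparse subspace clustering [14] links no two points from different subspaces when the affinity is below its maximum by a logarithmic factor. Conditions of this type run through later work [16, 18, 21], and [21] names affinities as near the maximum as possible as the goal.

Without noise, no condition is needed to *identify* the subspaces, since $d+1$ points on a $d$-dimensional subspace reveal themselves by a linear dependence. The question is whether one is needed to *compute* them. Every method we know of for arbitrary subspaces takes time exponential in their number or in their dimension. We show that the exponential cost can be avoided.

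### 1.2. Problem formulation

Let $S_1,\dots,S_L$ be distinct, nonzero, proper subspaces of $\mathbb R^n$. They may intersect or be nested. We observe $N$ points, $\mathcal X=\mathcal X_0\cup\mathcal X_1\cup\dots\cup\mathcal X_L$, where $\mathcal X_\ell\subset S_\ell$ has $N_\ell$ points and $\mathcal X_0$ holds the outliers. We know only a number $w\le 1/2$ such that $N_\ell\ge wN$ for all $\ell\ge1$. The task is to find the subspaces and the partition. Throughout,
$$\Lambda=\log_2(2/w).$$
For balanced clusters and a bounded ratio of outliers to inliers, $\Lambda$ is of order $\log L$.

The data are exact, so we work in exact real arithmetic. Random draws and elementary functions have unit cost, and singular value decompositions have polynomial cost. The letters $c,C$ denote positive numerical constants that may change from line to line.

### 1.3. Methods and contributions

#### 1.3.1. Methods

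The algorithm has three layers.

1. *Estimate one covariance.* Given a guess, reweight the data by a smooth window around it and form a Hermite tensor of order about $\Lambda$. A random contraction of this tensor sometimes improves the guess.
2. *Sharpen a normal vector.* Magnify the data along an approximate normal to a subspace and apply the first layer. This halves the error, and can be repeated.
3. *Cut at a gap.* Along a very accurate normal, the projections of the points show a wide multiplicative gap. Cut there and repeat. The span of what remains is exactly a subspace.

#### 1.3.2. Our contributions

- *No affinity condition.* Neither the sample size nor the running time depends on the angles between the subspaces.
- *Many subspaces.* The cost is polynomial in $n$ and quasi-polynomial in $1/w$. It is polynomial for up to $\exp((\log n)^c)$ balanced subspaces.
- *Structured outliers and noise.* The outliers may follow any mixture of centered Gaussians with bounded covariances. Under Gaussian noise we learn the law of the data with no separation assumption.
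- *A barrier to polynomial time.* With such outliers, statistical query algorithms need superpolynomial resources to detect even one hyperplane.

### 1.4. Models and typical results

We use two models.

- *Semi-random model.* The points are independent. Those of $\mathcal X_\ell$ are uniform on the unit sphere of $S_\ell$, and the outliers are uniform on the unit sphere of $\mathbb R^n$.
- *Bounded mixture model.* The points are independent draws from $p=\int N(0,\Sigma)\,d\nu(\Sigma)$, where $\nu$ is any probability measure on $\mathcal K=\{\Sigma:0\preceq\Sigma\preceq I\}$. A *component of weight at least $w$* is a matrix $\Sigma_*$ with $\nu(\{\Sigma_*\})\ge w$.

**Theorem 1.1.** *In the semi-random model, suppose $N\ge n^C\exp(\Lambda^C)$. There is an algorithm that, with probability at least $0.99$, returns exactly the subspaces $S_1,\dots,S_L$ and the partition $\mathcal X_0,\dots,\mathcal X_L$. It uses at most $Nn^C\exp(\Lambda^C)$ operations.*

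The constant $C$ from our proof is large. The theorem concerns the complexity of the problem and does not supply a practical method.

## 2. Main results

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm of a matrix or tensor. The *cost* of an algorithm bounds both its draws and its operations.

### 2.1. Estimating one covariance

**Theorem 2.1.** *Let $\Sigma_*$ be a component of weight at least $w$ of a bounded mixture. Let $0<\varepsilon\le1$ and $Q=(\Lambda/\varepsilon)^C$.*

*(a) An algorithm of cost $n^Ce^Q$ returns a symmetric matrix $\hat\Sigma$ such that $\|\hat\Sigma-\Sigma_*\|\le\varepsilon$ with probability at least $e^{-Q}$.*

*(b) If $\nu$ is supported on at most $1/w$ matrices, the same holds in Frobenius norm at cost $n^{C\Lambda}e^Q$.*

Repeating the algorithm gives a list that approximates every such component. The length of the list does not depend on $n$.

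### 2.2. Segmentation with outliers

**Theorem 2.2.** *Let $\Sigma_*$ be a component of weight at least $w$ of a bounded mixture, with nonzero eigenvalues at least $1/\kappa$, where $\kappa\ge1$. An algorithm of cost $n^C\exp((\kappa\Lambda)^C)$ returns at most $4/w$ subspaces. With probability at least $0.9$, one of them equals the range of $\Sigma_*$.*

The parameter $\kappa$ describes the spread of the points inside their subspace. It says nothing about the angles between subspaces.

Suppose $\nu$ consists of such components, with distinct proper ranges, together with any measure on nonsingular matrices. Pooling $C\Lambda$ runs gives, with high probability, a list containing all these ranges. Almost surely, a fresh point lies in a listed subspace only if the range of its covariance does. The intersection of the listed subspaces containing the point is therefore exactly its own subspace, or $\mathbb R^n$ for an outlier.

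### 2.3. Noisy data

Under noise, close subspaces cannot be told apart, and the natural target is the distribution.

**Theorem 2.3.** *Let $p=\sum_{\ell\le L}w_\ell N(0,\Sigma_\ell)$, with arbitrary weights and $\kappa^{-1}I\preceq\Sigma_\ell\preceq I$. Let $0<\varepsilon\le1/2$. An algorithm of cost $\exp((\kappa\log_2(2nL)/\varepsilon)^C)$ returns a finite mixture $\hat p$ of centered Gaussians such that $\mathrm{KL}(p\,\|\,\hat p)\le\varepsilon$ with probability at least $0.9$.*

Standard Gaussian points on subspaces, with added noise $N(0,\sigma^2I)$, fit this form after scaling, with $\kappa=1+\sigma^{-2}$. The mixture $\hat p$ may have more than $L$ components.

### 2.4. A lower bound

A *statistical query* of tolerance $\tau$ is a measurable function $f:\mathbb R^n\to[-1,1]$. The answer is any number within $\tau$ of $\mathbb E_pf$. This is a standard model for algorithms based on moments and other averages [12].

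**Theorem 2.4.** *Fix an integer $A\ge1$ and let $n$ be large. There are mixtures $p_0$ and $p_v$, with $v$ ranging over a set of unit vectors, each of at most $n^2$ centered Gaussians, such that:*

*(i) $p_v$ has the component $N(0,I-vv^T)$ with weight $n^{-2}$. All other covariances in $p_v$ and $p_0$ have their eigenvalues in $[1/2,3/2]$.*

*(ii) No algorithm making $n^A$ queries of tolerance $n^{-A}$ distinguishes $p_0$ from every $p_v$ with probability $2/3$.*

After scaling, these are instances of Theorem 2.2 with $\kappa=3/2$ and $w=n^{-2}$. Hence the cost in that theorem cannot be brought down to $\mathrm{poly}(n,1/w)$ by statistical queries.

## 3. Discussion and comparison with other work

### 3.1. Exact segmentation

- *Methods with an affinity condition.* The algorithms in [16, 18, 20, 21] are practical and need far fewer points than ours. Their guarantees do not cover nearly coincident subspaces.
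- *Algebraic methods.* Generalized PCA [22] fits polynomials of degree $L$, which have $\binom{n+L-1}{L}$ coefficients. The methods of [7, 15] allow many components but assume nondegenerate or smoothed instances.
- *Hyperplanes.* Chen, Li and Song [9] obtained time subexponential in $L$, and Diakonikolas and Kane [10] obtained quasi-polynomial time. Both use the fact that a hyperplane is described by one vector.
- *Arbitrary subspaces.* List-decoding methods [2, 17, 19] allow adversarial outliers and reach small error in time $n^{\mathrm{poly}(1/w)}$. The closest work is that of Anderson, Bafna, Buhai, Kothari and Steurer [1]. They cluster separated mixtures of centered Gaussians, and so arbitrary subspaces, in time $n^{O(1)}f(1/w)$, where their $f$ is a fourfold exponential. For bounded $\kappa$, Theorem 2.2 makes $f$ quasi-polynomial. Their theorem has no dependence on $\kappa$ and tolerates a small fraction of adversarial points.

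### 3.2. Mixtures of Gaussians

For well-conditioned mixtures with means, Chen, Kontonis and Shah [8] learn the distribution in time $n^{\mathrm{poly}(L/\varepsilon)}$. For centered mixtures, Theorem 2.3 makes the exponent polylogarithmic. The statistical query lower bounds of [11, 12] use components with nonzero means. We know of no earlier superpolynomial bound for centered mixtures.

### 3.3. Borrowed ideas and open questions

The positivity of even Hermite moments is the starting point of [1], where it is also used to reduce the dimension. Removing outliers with high-degree polynomials comes from [13]. Our window is chosen by the optimality condition for log-optimal portfolios [5]. Random contractions are a standard rounding device [4], and Gaussian reweighting appears in [6]. Descent on the smallest projected variance is used in [9]. The passage from a list to a density follows [10], and moment matching by duality is used in [11]. The main new ingredients are Lemmas 6.1, 6.2, 6.4 and 6.5.

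We do not know whether the semi-random model itself admits a polynomial-time algorithm. We also do not know whether the dependence on $\kappa$ can be removed for finite mixtures.

## 4. Geometric perspective on localization

Let $\Gamma\in\mathcal K$ be a guess for $\Sigma_*$, and add independent $N(0,I-\Gamma)$ noise to each point. A component $\Sigma$ now has covariance $I+\Delta$, where $\Delta=\Sigma-\Gamma$. The Hermite moment of order $2t$ in direction $\xi$ is proportional to
$$\int(\xi^T\Delta\xi)^t\,d\nu .$$
For even $t$ nothing cancels. When $t\ge\Lambda$, the weight $w$ costs only a factor $2$ after taking $t$th roots. So every direction in which our guess is wrong leaves a trace.

The trace can be masked. A component with $\Delta$ a multiple of $I$ contributes equally in all directions. To read directions off the tensor we need its Frobenius norm to be small, and so we must suppress such distant components. A hard cut does this, but it slices through the components at intermediate distance. Their contributions can then turn negative and cancel the signal.

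We use a window $\chi$ whose logarithm varies on a long scale $s$. The windowed moment of each component is then at least a positive multiple of
$$\tfrac12(\xi^T\Delta\xi)^t-(Ct^4/s^2)^t .$$
The error sits *inside* the $t$th power. A scale $s$ polynomial in $\Lambda$ therefore makes it smaller than the signal of a component of weight $w$.

## 5. Background on Gaussian analysis

For a tensor $T$, let $T[u_1,\dots,u_j]$ be its contraction with $u_1,\dots,u_j$ in the first $j$ indices. We write $T[v^j]$ when all the vectors equal $v$. The symmetric Hermite tensors $H_k(x)$ are defined by
$$\sum_k H_k(x)[\xi^k]/k!=e^{\langle\xi,x\rangle-|\xi|^2/2}.$$
Put $f_U=\langle U,H_k\rangle$. For standard Gaussian $g$ we have $\mathbb Ef_U(g)^2\le k!\|U\|_F^2$. For symmetric $U$, the derivative $\nabla^jf_U$ is $k!/(k-j)!$ times the contraction of $U$ with $H_{k-j}$. We write $\mathbb E_\Delta$ for expectation under $N(0,I+\Delta)$.

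**Lemma 5.1.** *If $\|\Delta\|\le1$, $\|\Delta\|_F\le R$ and $R\ge1$, then $\mathbb E_\Delta f_U^2\le(8kR)^k\|U\|_F^2$.*

*Proof.* Write $x=Bg$ with $B=(I+\Delta)^{1/2}$. By the generating function, $H_k(x)$ is the symmetrization of
$$\sum_i\binom k{2i}(2i-1)!!\;\Delta^{\otimes i}\otimes B^{\otimes(k-2i)}H_{k-2i}(g).$$
For $\|U\|_F=1$, the $L^2$ norm of $f_U$ is thus at most $\sum_i\binom k{2i}(kR)^i(2k)^{k/2-i}\le2^k(2kR)^{k/2}$. ∎

We quote two results.

**Theorem 5.2** (Banach [3]). *If $T$ is symmetric of order $k$ and $|T[\xi^k]|\le b$ for all unit $\xi$, then $|T[u_1,\dots,u_k]|\le b$ for all unit $u_1,\dots,u_k$.*

**Theorem 5.3** (Diakonikolas, Kane and Kongsgaard [23]). *Suppose a fraction $\alpha<1/2$ of at least $Cd/\alpha$ points in $\mathbb R^d$ are independent draws from a law with covariance at most $\sigma^2I$. A polynomial-time algorithm returns $O(\alpha^{-2})$ vectors. With high probability, one is within $O(\sigma\alpha^{-1/2}\log(1/\alpha))$ of the mean of that law.*

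## 6. Proofs

### 6.1. Smooth windows

Fix $\Gamma\in\mathcal K$ and add noise as in Section 4. Every $\Delta=\Sigma-\Gamma$ has $\|\Delta\|\le1$. Let $\Delta_*=\Sigma_*-\Gamma$, and let $\mathbb E$ denote expectation under the noisy mixture.

Fix an even $t\ge2$, a scale $s\ge16t$ and a radius $R\ge1$. Put $k=2t$ and $Z=(s^2k^2+8kR)^k$. For symmetric $U$ of order $k$ with $\|U\|_F=1$, define
$$F_U=\frac1Z\sum_{j=0}^ks^{2j}\|\nabla^jf_U\|_F^2 .$$
A *window* is a function $\chi=1/(1+F)$, with $F$ in the convex hull of $0$ and the $F_U$.

**Lemma 6.1.**

*(i) Every window obeys $\|\nabla^j\chi\|_F\le j!\,(4/s)^j\chi$ pointwise.*

*(ii) If $\|\Delta_*\|_F\le R$, every window obeys $\mathbb E_{\Delta_*}\chi\ge1/2$.*

*(iii) At cost $(nt)^{Ct}$ we can find, with probability at least $0.9$, a window such that $\mathbb E\chi F_U\le2$ for all $U$.*

*Proof.* (i) The vector $\Phi=(s^j\nabla^jf_U)_{j\le k}$ satisfies $\|\nabla^i\Phi\|_F\le s^{-i}\|\Phi\|_F$. Since $F_U=\|\Phi\|_F^2/Z$, Leibniz's rule gives $\|\nabla^iF_U\|_F\le(2/s)^iF_U$. The same bound holds for $F$. Differentiating $\chi(1+F)=1$ and using induction on $j$, we get
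$$\|\nabla^j\chi\|_F\le\sum_{i=1}^j\binom ji\Big(\frac2s\Big)^i\|\nabla^{j-i}\chi\|_F\le j!\Big(\frac4s\Big)^j\chi\sum_{i\ge1}\frac{2^{-i}}{i!}.$$
The last sum is less than $1$.

(ii) Lemma 5.1 gives $\mathbb E_{\Delta_*}\|\nabla^jf_U\|_F^2\le k^{2j}(8kR)^{k-j}$. Hence $\mathbb E_{\Delta_*}F\le1$, and Jensen's inequality finishes the proof.

(iii) Let $\bar F$ be the sum of $F_U$ over an orthonormal basis of symmetric tensors. It dominates every $F_U$. Use $s^{2j}\le Z$, Lemma 5.1 with radius $\sqrt n$, and Gaussian hypercontractivity. These give $\mathbb E\bar F^2\le B:=(nt)^{Ct}$.

We increase $\phi(F)=\mathbb E\log(1+F)$, starting from $F=0$. Suppose $\mathbb E\chi F_U\ge3/2$ for some $U$. Along the segment from $F$ to $F_U$, the initial slope of $\phi$ is $\mathbb E\chi F_U-\mathbb E\chi F\ge1/2$, and the second derivative is at least $-B$. A step of length $1/(2B)$ therefore gains $1/(8B)$. Since $0\le\phi\le\sqrt B$, there are at most $8B^{3/2}$ such steps.

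At each step, estimate the quadratic form $U\mapsto\mathbb E\chi F_U$ to within $1/8$ from fresh draws. If its top eigenvalue is at least $7/4$, step toward the corresponding $F_U$. Otherwise stop. By Chebyshev's inequality, $(nt)^{Ct}$ draws make all the estimates accurate. ∎

For the window in (iii), define
$$m_\Delta=\mathbb E_\Delta\chi,\qquad T_\Delta=\mathbb E_\Delta[\chi H_{2t}],\qquad T=\int T_\Delta\,d\nu,\qquad M=8t(ts^2+4R).$$
Since $f_U^2\le ZF_U$, we have $\mathbb E\chi|f_U|\le\sqrt{2Z}\le M^t$. Therefore
$$\|T\|_F\le M^t,\qquad \nu(\{\Sigma\})\,\|T_\Delta\|_F\le M^t\ \text{ for every }\Sigma. \tag{6.1}$$

**Lemma 6.2** (Near-positivity). *Let $\beta=(16t/s)^2$. In each of the two cases below,*
$$|Y-m_\Delta a^t|\le m_\Delta\sum_{i=1}^t\eta^i|a|^{t-i}\qquad\text{and}\qquad Y\ge m_\Delta\big(\tfrac12a^t-(3\eta)^t\big).$$

*(a) For $|\xi|\le1$: $\;Y=T_\Delta[\xi^{2t}]/(2t-1)!!$, $\;a=\xi^T\Delta\xi$ and $\eta=4t^2\beta$.*

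*(b) For symmetric $A$ with $\|A\|_F=1$: $\;Y=\langle T_\Delta,A^{\otimes t}\rangle$, $\;a=\langle A,\Delta\rangle$ and $\eta=4t^3b$, where $b=\min\{1,\ \beta+\|A\|(1+\|\Delta\|_F)\}$.*

*Proof.* The sum is at most $a^t/2$ when $|a|\ge3\eta$, and at most $(3\eta)^t$ otherwise. So the first inequality implies the second.

A Gaussian change of measure gives
$$\mathbb E_\Delta\big[\chi(x)e^{\langle\xi,x\rangle-|\xi|^2/2}\big]=e^{\xi^T\Delta\xi/2}\;\mathbb E_\Delta\chi\big(x+(I+\Delta)\xi\big).$$
Differentiate $2t$ times at $\xi=0$. This expresses $T_\Delta$ as a sum over the partial matchings of its $2t$ indices. Each matched pair carries $\Delta$, and the $2j$ unmatched indices carry
$$D_j=(I+\Delta)^{\otimes2j}\,\mathbb E_\Delta\nabla^{2j}\chi .$$
We have $D_0=m_\Delta$. By Lemma 6.1(i), $\|D_j\|_F\le(2j)!\,(8/s)^{2j}m_\Delta\le\beta^jm_\Delta$.

(a) The perfect matchings give the main term. At most $(2t)^{2j}(2t-1)!!$ matchings leave $2j$ indices unmatched, and each contributes at most $\beta^jm_\Delta|a|^{t-j}$.

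(b) A matching links the $t$ copies of $A$ into cycles and paths.

- A cycle with one copy, which we call a loop, contributes $a$.
- A cycle with $r\ge2$ copies contributes $\operatorname{tr}((A\Delta)^r)$, of modulus at most $\|A\Delta\|_F^r\le b^r$.
- A path with $r$ copies gives the matrix $A(\Delta A)^{r-1}$, of Frobenius norm at most $\|A\|^{r-1}$. If there are $j$ paths, their matrices are contracted with $D_j$. So each path contributes at most $\beta\|A\|^{r-1}\le b^r$.

A matching with $i$ copies outside loops thus contributes at most $m_\Delta b^i|a|^{t-i}$. There are at most $\binom ti(2i)^{2i}\le(4t^3)^i$ such matchings. The one with $i=0$ gives the main term. ∎

### 6.2. From a tensor to a direction

**Lemma 6.3** (Random contraction). *Let $T\in(\mathbb R^m)^{\otimes j}\otimes\mathbb R^{m'}$ be nonzero. In time polynomial in the size of $T$, one can draw a random unit vector $u$ with the following property. For every unit $v$ and $\rho>0$ with $|T[v^j]|\ge\rho^j\|T\|_F$,*
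$$\mathbb P\{\langle u,v\rangle\ge\rho/16\}\ge e^{-Cj/\rho^2}.$$

*Proof.* Let $T_i=T[g_1,\dots,g_i]$ for independent standard Gaussian vectors $g_1,g_2,\dots$. Choose $i$ uniformly in $\{0,\dots,j-1\}$. Contract all indices of $T_i$ but the first with a standard Gaussian tensor, and normalize the resulting vector $y$.

Put $K=4/\rho$, and
$$a_i=\|T_i\|_F,\qquad b_i=|T_i[v^{j-i}]|,\qquad c_i=\|T_i[v]\|_F .$$
Call $i$ *good* if $c_i\ge a_i/K>0$. If a good $i$ is chosen, then $\mathbb E|y|^2=a_i^2$ and $\langle y,v\rangle\sim N(0,c_i^2)$. With probability at least $1/6$ we then have $\langle y,v\rangle\ge c_i/2$ and $|y|\le2a_i$. In that case $\langle u,v\rangle\ge1/(4K)=\rho/16$.

Suppose $b_i\ge\rho^{j-i}a_i>0$, as holds for $i=0$, and suppose $i$ is not good. Write $g_{i+1}=\zeta v+g^\perp$ with $g^\perp\perp v$. With probability at least $e^{-CK^2}$,
$$\zeta\in[K,2K],\qquad\|T_i[g^\perp]\|_F\le2a_i,\qquad\big\langle T_i[g^\perp,v^{j-i-1}],\,T_i[v^{j-i}]\big\rangle\ge0 .$$
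Indeed, the last two events are independent of $\zeta$ and have probabilities at least $3/4$ and $1/2$. On this event, $a_{i+1}\le2Kc_i+2a_i\le4a_i$ and $b_{i+1}\ge Kb_i$. Hence $b_{i+1}\ge\rho^{j-i-1}a_{i+1}$.

If we reach $i=j-1$ in this way, then $c_i=b_i\ge\rho a_i$, so this index is good. A good index thus occurs with probability at least $e^{-CjK^2}$. The first one is chosen with probability $1/j$. ∎

**Lemma 6.4** (Errors are visible). *Suppose $\|\Delta_*\|_F\le R$ and $0<\delta\le1$. Put $\gamma=(w^{1/t}\delta/16)^3$ and $s=64t^2/\sqrt\gamma$. Then every unit $v$ with $|\Delta_*v|\ge\delta$ satisfies $\|T[v^{t/2}]\|_F\ge\gamma^t$.*

*Proof.* Let $\bar T=T/(2t-1)!!$. In Lemma 6.2(a) we have $\eta=\gamma/4$, so $|\bar T[\xi^{2t}]|\le2$ for unit $\xi$. By Theorem 5.2, the same bound holds on any $2t$ unit vectors.

Put $u=\Delta_*v/|\Delta_*v|$ and $\tau=\gamma^{2/3}$. The values of $\xi^T\Delta_*\xi$ at $\xi=(v\pm\tau u)/2$ differ by $\tau|\Delta_*v|$. So for one sign, $|\xi^T\Delta_*\xi|\ge\tau\delta/2$. Integrate Lemma 6.2(a) over $\nu$ and use Lemma 6.1(ii):
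$$\bar T[\xi^{2t}]\ge\frac w4\Big(\frac{\tau\delta}2\Big)^t-\gamma^t\ge(4\gamma)^t-\gamma^t .$$
Now expand the left side by the binomial theorem. The terms with fewer than $t/2$ copies of $v$ total at most $2\tau^{3t/2}=2\gamma^t$. The other terms total at most $\|\bar T[v^{t/2}]\|_F$. This norm is therefore at least $(4^t-3)\gamma^t\ge\gamma^t$. ∎

Below, each use of $T$ rests on (6.1) and on a known lower bound $\theta^t$ for a contraction of $T$. The algorithm replaces $T$ by an empirical average within $\theta^t/4$ of it in Frobenius norm. By Lemma 5.1 and Chebyshev's inequality, this costs $(nt)^{Ct}(1+\theta^{-2t})$. It changes the ratio $\rho$ in Lemma 6.3 by a constant factor. All rounds use fresh draws.

### 6.3. Proof of Theorem 2.1

After every update of $\Gamma$ we project it onto the convex set $\mathcal K$ in Frobenius norm. This cannot increase $\|\Delta_*\|_F$. We prove part (a) in four steps.

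*Step 1: a rough start.* Under $N(0,\Sigma_*)$, the matrix $xx^T$ has mean $\Sigma_*$ and covariance at most $2I$. Apply Theorem 5.3 with $\alpha=w/2$ and choose one output at random. With probability at least $cw^2$ we obtain $\Gamma$ with $\|\Delta_*\|_F\le R_0=C/w$.

*Step 2: dimension reduction.* Use Lemma 6.4 with $t=2$, $R=R_0$ and $\delta=\varepsilon/4$. View the empirical tensor as an $n\times n^3$ matrix. Let $V$ be spanned by its left singular vectors with singular values at least $\gamma^2/2$. By (6.1), $\dim V\le(w\varepsilon)^{-C}$.

A unit vector $v\perp V$ has $\|T[v]\|_F<\gamma^2$, and so $|\Delta_*v|<\varepsilon/4$. Hence $\|\Delta_*-P_V\Delta_*P_V\|\le\varepsilon/2$. It remains to estimate $P_V\Sigma_*P_V$ to within $\varepsilon/2$. The projections of the data onto $V$ form a bounded mixture, and $P_V\Gamma P_V$ is still a rough start. After halving $\varepsilon$, we may thus assume $n\le(w\varepsilon)^{-C}$.

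From now on $t$ is an even integer in $[\Lambda,\Lambda+2]$, so that $w\ge2^{-t}$.

*Step 3: descent in Frobenius norm.* Suppose $\|\Delta_*\|_F\le R$ with $R\ge200t^3$. Take $s=16t$, so that $M\le48tR$. If $\|\Delta_*\|_F\ge R/2$, Lemma 6.2(b) with $A=\Delta_*/\|\Delta_*\|_F$ gives
$$\langle T,A^{\otimes t}\rangle\ge\frac w4\Big(\frac R2\Big)^t-(12t^3)^t\ge\Big(\frac R{16}\Big)^t .$$
Regard $T$ as a tensor of order $t$ on $\mathbb R^{n\times n}$, and apply Lemma 6.3 with $\rho=c/t$. With probability at least $e^{-Ct^3}$ we obtain a matrix $u$ with $\|u\|_F=1$ and $\langle u,\Delta_*\rangle\ge\alpha R$, where $\alpha=\rho/32$. Adding $\alpha Ru$ to $\Gamma$ then gives $\|\Delta_*\|_F^2\le(1-\alpha^2)R^2$. If instead $\|\Delta_*\|_F<R/2$, this bound holds with no update.

The algorithm tosses a coin to decide whether to update, and multiplies $R^2$ by $1-\alpha^2$. Starting from $R_0$, at most $Ct^3$ rounds bring $R$ below $200t^3$. They all succeed with probability at least $e^{-Ct^6}$.

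*Step 4: descent in operator norm.* Fix $R=200t^3$. Lemmas 6.3 and 6.4 and (6.1) give the following. If $v$ is a unit vector with $|\Delta_*v|\ge\delta$, then with probability at least $\exp(-(t/\delta)^C)$ we draw a unit $u$ with $\langle u,v\rangle\ge(\delta/t)^C$.

Suppose $\|\Delta_*\|>\varepsilon$. Apply this fact to an eigenvector $v$ whose eigenvalue has modulus $\|\Delta_*\|$. We obtain $u$ with $|\Delta_*u|\ge|\langle u,\Delta_*v\rangle|\ge(\varepsilon/t)^C$. Apply it again, with a new window, to $\Delta_*u/|\Delta_*u|$. We obtain a unit $u'$ with
$$\langle u',\Delta_*u\rangle\ge\alpha':=(\varepsilon/t)^{C}.$$
Adding $\alpha'u'u^T$ to $\Gamma$ lowers $\|\Delta_*\|_F^2$ by at least $\alpha'^2$.

So $\|\Delta_*\|\le\varepsilon$ holds after at most $R^2/\alpha'^2$ successful rounds. The algorithm chooses the number of rounds uniformly between $0$ and this bound. All guesses are right with probability at least $\exp(-(t/\varepsilon)^C)$. Each round costs $(nt/\varepsilon)^{Ct}$, where $n$ is the reduced dimension. This proves (a).

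*Part (b).* Run Steps 1 and 3 in the full space. Suppose that $\varepsilon<\|\Delta_*\|_F\le R=200t^3$, and choose $s$ so that $\beta=\varepsilon/(192t^3)$. Then $12t^3\le M\le(t/\varepsilon)^C$.

For each atom with $\Delta\neq0$, apply Lemma 6.2(b) to $\Delta/\|\Delta\|_F$ and use (6.1). This gives $\nu(\{\Sigma\})\,m_\Delta\|\Delta\|_F^t\le4M^t$. There are at most $2^t$ atoms, so
$$\int m_\Delta\|\Delta\|_F^t\,d\nu\le(4M)^t .$$
Now take $A=\Delta_*/\|\Delta_*\|_F$. Lemma 6.2(b) and Minkowski's inequality give
$$\langle T,A^{\otimes t}\rangle\ge(\varepsilon/4)^t-\big(12t^3(\beta+5M\|A\|)\big)^t .$$

If $\|A\|\le\beta/(5M)$, the right side is at least $(\varepsilon/8)^t$. Lemma 6.3 then draws $u$ with $\|u\|_F=1$ and $\langle u,\Delta_*\rangle\ge(\varepsilon/t)^C$, and we step along $u$. Otherwise $\|\Delta_*\|>\varepsilon\beta/(5M)$, and a round of Step 4 applies with this threshold. A coin toss chooses between the two. In either case $\|\Delta_*\|_F^2$ drops by $(\varepsilon/t)^C$ with probability at least $\exp(-(t/\varepsilon)^C)$. We conclude as in Step 4. ∎

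### 6.4. Proof of Theorem 2.2

Let $S$ be the range of $\Sigma_*$, let $P$ be its projector, and put $\sigma(v)=(v^T\Sigma_*v)^{1/2}$. Then $|Pv|\le\sqrt\kappa\,\sigma(v)$. Put $\theta_0=1/(8\sqrt\kappa)$ and $\alpha=w/100$.

Draw a reference sample $\mathcal X$ of size $N=\lceil Cn/w^3\rceil$. Call the $N_*$ points that come from $\Sigma_*$ the *inliers*. With probability at least $0.99$ we have $N_*\ge wN/2$, and the following hold for all $v$ and all $r\ge0$.

- **(R1)** Every inlier obeys $|\langle v,x\rangle|\le N\sigma(v)$.
- **(R2)** The fraction of inliers in the slab $\{|\langle v,x\rangle|\le r\}$ is within $\alpha$ of $\mathbb P\{\sigma(v)|g|\le r\}$, where $g\sim N(0,1)$.

The first is a bound on the norms of standard Gaussian vectors. The second is the Vapnik–Chervonenkis inequality, since slabs have VC dimension $O(n)$. The probability in (R2) is at most $r/\sigma(v)$, and it exceeds $2/3$ when $r\ge\sigma(v)$.

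All calls to Theorem 2.1 use fresh draws. Each call has a fixed budget, and returns nothing if it exceeds the budget or meets a singular linear system. We proceed in four steps.

*Step 1: halving the error of a normal.* Let $W\supseteq S$ be a subspace, and let $v\in W$ be a unit vector with $\sigma(v)\le\theta\le\theta_0$. We claim that one successful call to Theorem 2.1(a) gives a unit $v'\in W$ with $\sigma(v')\le\theta/2$.

Project each draw $x$ onto $W$, set $b=\langle v,x\rangle/\theta$, and keep $(x,b)$ with probability $e^{-b^2/2}$. Consider a component under which $(x,b)$ has covariance $\Omega$ and $b$ has variance $a$. It is kept with probability $(1+a)^{-1/2}$, and it becomes a centered Gaussian with covariance
$$\Omega'=\Omega-\frac{\Omega ee^T\Omega}{1+a}\succeq\frac\Omega{1+a},$$
where $e$ is the last coordinate vector. Both diagonal blocks of $\Omega'$ are at most $I$, so $\Omega'\preceq2I$. The kept points, divided by $\sqrt2$, thus form a bounded mixture. For $\Sigma_*$ we have $a\le1$, so its new weight and the acceptance rate are both at least $w/2$.

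Let $\Omega,\Omega'$ now refer to $\Sigma_*$. A successful call gives $\hat\Omega$ with $\|\hat\Omega-\Omega'\|\le\varepsilon=1/(160\kappa)$. Writing $z=(-h,1)$, minimize $z^T\hat\Omega z+2\varepsilon|h|^2$ over $h\in W$. At $h=Pv/\theta$ we have $z^T\Omega'z=0$ and $|h|^2\le\kappa$, so the minimum is at most $4\varepsilon\kappa$. The minimizer therefore obeys
$$z^T\Omega'z+\varepsilon|h|^2\le5\varepsilon\kappa .$$
Hence $\theta|h|\le1/2$ and $\sigma(v-\theta h)^2=\theta^2z^T\Omega z\le10\varepsilon\kappa\theta^2=\theta^2/16$. Normalizing $v-\theta h$ proves the claim.

*Step 2: keeping the list short.* Call a list of unit vectors in $W$ *$\theta$-good* if some member has $\sigma(v)\le\theta$. Given a $\theta$-good list with $\theta\le\theta_0$, we build a $\theta/2$-good list of length at most $8/w$.

Apply Step 1 to each member $\lceil\log_2(100/w)\rceil$ times in succession. Repeat this $\exp((\kappa\Lambda)^C)\log(1/\delta)$ times. With probability $1-\delta$, some result $v^*$ has $\sigma(v^*)\le r:=w\theta/100$.

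Now scan the results. Keep $v$ if its slab $\{|\langle v,x\rangle|\le r\}$ contains at least $wN/8$ points of $\mathcal X$ outside the slabs already kept. At most $8/w$ vectors are kept. The slab of $v^*$ contains at least $N_*/2$ inliers, and fewer than $wN/8\le N_*/4$ of them remain uncovered. So some kept slab contains at least $wN_*/32$ inliers. By (R2), its vector obeys $r/\sigma(v)\ge w/32-\alpha\ge w/50$. That is, $\sigma(v)\le\theta/2$.

*Step 3: finding a gap.* Put $K=N/\alpha$. A *cut* of $\mathcal I\subseteq\mathcal X$ is a proper subset $\{x\in\mathcal I:|\langle v,x\rangle|\le r\}$, with $r>0$, such that no point of $\mathcal I$ has $r<|\langle v,x\rangle|\le Kr$.

Every cut keeps either all the inliers of $\mathcal I$ or at most $2\alpha N_*$ of them. Indeed, if it keeps more, then (R2) gives $\sigma(v)\le r/\alpha$. By (R1), every inlier then has $|\langle v,x\rangle|\le Kr$.

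Suppose $\mathcal I$ contains at least $N_*/2$ inliers, and let $W$ be its span. By (R2) with $r=0$, we have $W\supseteq S$. We claim that if $W\ne S$, the following search finds, with high probability, a cut that keeps all the inliers of $\mathcal I$.

Let $\lambda$ be the smallest nonzero singular value of the matrix with columns $\mathcal I$, and let $v_0\in W$ be its left singular vector. All points of $\mathcal I$ have $|\langle v_0,x\rangle|\le\lambda$, so (R2) gives $\sigma(v_0)\le3\lambda$.

- If $3\lambda\le\theta_0$, start from the $3\lambda$-good list $\{v_0\}$.
- Otherwise, run Theorem 2.1(a) repeatedly with accuracy $\theta_0^2/2$. For each output, list the unit vector of $W$ that minimizes its quadratic form. Since $W$ contains a unit vector orthogonal to $S$, this list is $\theta_0$-good with high probability.

Now apply Step 2 $O(N\log K)$ times, until the list is $\lambda K^{-N-3}$-good. Let $v$ be its good member, and put $r_0=\lambda K^{-N-2}$. By (R1), all inliers have $|\langle v,x\rangle|\le r_0$. Since $v$ is a unit vector in $W$, some point of $\mathcal I$ has $|\langle v,x\rangle|\ge\lambda/\sqrt N>r_0K^{N+1}$. One of the $N+1$ intervals $(r_0K^i,r_0K^{i+1}]$, $0\le i\le N$, contains no value $|\langle v,x\rangle|$. This gives the cut, and the search finds it by trying every listed $v$ and every $i$.

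*Step 4: peeling.* Start with $\mathcal R=\mathcal X$, and repeat the following while $|\mathcal R|\ge wN/4$.

1. Set $\mathcal I=\mathcal R$.
2. As long as the search finds a cut of $\mathcal I$ with at least $wN/4$ points, replace $\mathcal I$ by that cut.
3. Output the span of $\mathcal I$ and delete $\mathcal I$ from $\mathcal R$.

There are at most $4/w$ outputs, and at most $N$ searches for each. So Step 2 is used $\mathrm{poly}(N)$ times, and we can take $\delta=N^{-C}$.

Each deleted set contains either all the remaining inliers or at most $2\alpha N_*$ of them. Sets of the second kind remove at most $8\alpha N_*/w<N_*/2$ inliers in total. The loop cannot end while $N_*/2\ge wN/4$ inliers remain. Hence some deleted set contains at least $N_*/2$ inliers. The search found no large cut of this set, so by Step 3 its span is $S$. ∎

### 6.5. Proof of Theorem 1.1

A random subsample of $N'$ points is within $N'^2/N$ in total variation of independent draws from the mixture with weights $N_\ell/N$. By enlarging $C$, we may assume that we have independent draws.

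We find the subspaces in order of dimension $d=1,\dots,n-1$. Suppose those of dimension below $d$ are known, and discard the draws that lie in them. Multiply each remaining draw by the norm of an independent standard Gaussian vector in $\mathbb R^d$.

Consider a point that is uniform on the sphere of a subspace with dimension $D\ge d$ and projector $P$. After this scaling it has law $N(0,BP)$, where $B\sim\mathrm{Beta}(d/2,(D-d)/2)$, and $B=1$ if $D=d$. This includes the outliers, for which $D=n$. We therefore have a bounded mixture. Each $d$-dimensional $S_\ell$ is the range of a component of weight at least $w$, with $\kappa=1$.

Run Theorem 2.2 $C\log(n/w)$ times. Retain the $d$-dimensional outputs that contain at least one of $Cw^{-1}\log(n/w)$ fresh undiscarded draws. Almost surely, such an output contains the whole subspace of that draw, and hence equals it. With high probability, all the $d$-dimensional $S_\ell$ are retained. Each stage has a fixed budget of draws. This suffices while some subspace remains, because the undiscarded draws then have probability at least $w$.

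Finally, assign each point of $\mathcal X$ to the $S_\ell$ of least dimension that contains it, and to $\mathcal X_0$ if there is none. This is almost surely correct. ∎

### 6.6. Proof of Theorem 2.3

If $\Sigma,\Sigma'\succeq\kappa^{-1}I$ and $D=\Sigma-\Sigma'$, then
$$\mathrm{KL}\big(N(0,\Sigma)\,\|\,N(0,\Sigma')\big)\le\tfrac12\operatorname{tr}(\Sigma'^{-1}D\Sigma^{-1}D)\le\tfrac12\kappa^2\|D\|_F^2,$$
because the middle term is the symmetrized divergence.

Repeat Theorem 2.1(b) with $w=\varepsilon/(4Ln\kappa^2)$ and accuracy $\varepsilon/(2\kappa)$. With probability $0.99$, the resulting list approximates every component of weight at least $w$. Project the list onto $\{\kappa^{-1}I\preceq\Sigma\preceq I\}$, and let $\varphi_1,\dots,\varphi_J$ be the corresponding densities. Match each lighter component to an arbitrary member of the list, at divergence at most $\kappa^2n/2$. By joint convexity, some mixture $\sum_j\pi_j\varphi_j$ has divergence at most $\varepsilon/4$ from $p$.

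Requiring $\pi_j\ge\varepsilon/(8J)$ for all $j$ raises the optimum by at most $\varepsilon/4$. On this part of the simplex, the function $\pi\mapsto-\log\sum_j\pi_j\varphi_j(x)$ is convex, with partial derivatives bounded by $8J/\varepsilon$. Projected stochastic gradient descent with $\mathrm{poly}(J/\varepsilon)$ draws therefore comes within $\varepsilon/2$ of the optimum, with probability $0.99$. ∎

### 6.7. Proof of Theorem 2.4

The next lemma says that a few perturbations along the coordinate axes can mask any other small perturbation. For a symmetric $r\times r$ matrix $E$, put $q_E(\xi)=\xi^TE\xi$ and $\psi(E)=(q_E^t)_{0\le t\le D}$. Thus $\psi(E)$ lies in the direct sum $\mathcal P$ of the spaces of forms of degrees $0,2,\dots,2D$.

**Lemma 6.5.** *The convex cone generated by the vectors $\psi(E)$ with $\|E\|\le1$, and by the vectors $-\psi((j/D)e_ie_i^T)$ with $1\le i\le r$ and $0\le j\le D$, is all of $\mathcal P$.*

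*Proof.* Otherwise there is a nonzero linear functional $\mu=(\mu_t)$ with $\sum_t\mu_t(q_E^t)\ge0$ for $\|E\|\le1$, and with equality at each $(j/D)e_ie_i^T$. A polynomial of degree at most $D$ with $D+1$ roots vanishes. Hence $\mu_t(\xi_i^{2t})=0$ for all $i$ and $t$.

Let $t\ge1$ be least with $\mu_t\ne0$. Scaling $E$ to zero shows that $\mu_t(q^t)\ge0$ for every quadratic form $q$. Pick a monomial on which $\mu_t$ is nonzero, and a variable that occurs in it, say $\xi_1$. Let $j$ be least such that $\mu_t(\xi_1^{2t-j}\ell^j)\ne0$ for some linear form $\ell$ in the other variables. Powers of linear forms span all forms of a given degree, so $j$ exists and $0<j<2t$.

Take $q=(z\xi_1+\epsilon\ell)^2-\xi_1^2$, and put $\varphi(z)=(z^2-1)^t$. As $\epsilon\downarrow0$,
$$\mu_t(q^t)=\frac{\epsilon^j}{j!}\,\varphi^{(j)}(z)\,\mu_t(\xi_1^{2t-j}\ell^j)+O(\epsilon^{j+1}).$$
So $\varphi^{(j)}$ never changes sign. But Rolle's theorem and a count of roots show that $\varphi^{(j)}$ has a simple root in $(-1,1)$ whenever $0<j<2t$. ∎

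Put $r=4A+2$, $D=r^2+r$, $k=\lceil n^{1/(2r)}\rceil$ and $\delta=4r/k$. Constants in $O(\cdot)$ depend only on $A$. Write $G_\Delta=N(0,I+\Delta)$. For a signed measure $\pi$, let $\hat\pi(\alpha)$ be its coefficients in the orthonormal Hermite basis. Then
$$\sum_\alpha\hat G_\Delta(\alpha)\,\xi^\alpha/\sqrt{\alpha!}=e^{\xi^T\Delta\xi/2}. \tag{6.2}$$
Suppose $\pi$ has Gaussian tails and $\hat\pi\in\ell_2$. Comparing Laplace transforms shows that $\pi$ has a density in $L^2(G_0)$ of norm $\|\hat\pi\|_{\ell_2}$. So $|\pi(f)|\le\|\hat\pi\|_{\ell_2}$ for every query $f$. The proof has three steps.

*Step 1: the construction.* Let $p_0$ be the uniform mixture of the Gaussians $G_{\delta(j/D)e_ie_i^T}$, over $i\le n$ and $0\le j\le D$.

Choose a uniformly random $k$-subset $H$ of the coordinates. Let $v=a/|a|$, where the $a_i$ are independent and uniform on $[1,2]$ for $i\in H$, and zero elsewhere. For $J\subseteq H$, let $v_J$ be the restriction of $v$ to $J$, and put
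$$\pi_J=\sum_{J'\subseteq J}(-1)^{|J\setminus J'|}G_{-v_{J'}v_{J'}^T},\qquad\rho_v=G_{-vv^T}-\sum_{|J|\le r}\pi_J .$$
By (6.2), $\pi_J$ carries exactly those coefficients of $G_{-vv^T}$ whose index has support $J$. So $\rho_v$ carries those whose support has more than $r$ elements.

Let $1\le|J|\le r$. Then $|v_J|^2\le\delta$, so $\pi_J$ is a combination of $O(1)$ Gaussians $G_{\delta E}$, with $E$ supported on $J$ and $\|E\|\le1$. Apply Lemma 6.5 once to plus and minus each vector in a basis of $\mathcal P$. This yields a combination $\lambda_J$ of $O(1)$ such Gaussians, with coefficients $O(1)$, that has two properties:

- negative coefficients occur only on components of $p_0$;
- the Hermite coefficients of $\pi_J+\lambda_J$ vanish up to degree $2D$.

Put $\lambda_\emptyset=-G_0$. The coefficients of degree $2t$ of $G_{\delta E}$ have $\ell_2$ norm at most $\|\delta E\|_F^t$. Hence, for every query,
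$$\sum_{|J|\le r}|(\pi_J+\lambda_J)(f)|=O(k^{r-D-1})=O(n^{-r/2}). \tag{6.3}$$
Define
$$p_v=p_0+n^{-2}\Big(G_{-vv^T}+\sum_{|J|\le r}\lambda_J\Big)=p_0+n^{-2}\Big(\rho_v+\sum_{|J|\le r}(\pi_J+\lambda_J)\Big).$$
The second form shows that $p_v$ has total mass $1$. The negative coefficients total $O(k^rn^{-2})=O(n^{-3/2})$, while each component of $p_0$ has weight at least $1/(n(D+1))$. So for large $n$, $p_v$ is a probability mixture with $O(n)$ components, and (i) holds.

*Step 2: one query.* Fix $f$, and let $\bar\rho=\mathbb E_v[\operatorname{sign}(\rho_v(f))\,\rho_v]$. Then $\bar\rho(f)=\mathbb E_v|\rho_v(f)|$. By (6.2), $|\hat G_{-vv^T}(\alpha)|\le\sqrt{|\alpha|!/\alpha!}\;v^\alpha$. With $(H',v')$ an independent copy of $(H,v)$, the multinomial theorem gives
$$\sum_\alpha\hat{\bar\rho}(\alpha)^2\le\mathbb E\sum_\alpha|\hat\rho_v(\alpha)\hat\rho_{v'}(\alpha)|\le\mathbb E\,\frac{\mathbf 1\{|H\cap H'|>r\}}{1-\langle v,v'\rangle}.$$

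Given $H$ and $H'$, the quantity $1/(1-\langle v,v'\rangle)=2/|v-v'|^2$ has mean $O(k)$. If $H\ne H'$, this holds because $|v-v'|^2\ge1/(4k)$. If $H=H'$, fix four coordinates $i_0,\dots,i_3\in H$. The event $|v-v'|\le\epsilon$ confines each of the three ratios $a_{i_j}/a_{i_0}$ to an interval of length $O(\epsilon\sqrt k)$. Its probability is thus $O((\epsilon\sqrt k)^3)$, which gives the same bound on the mean.

Also $\mathbb P\{|H\cap H'|>r\}\le(k^2/n)^{r+1}$. The sum above is therefore $O(k^{2r+3}n^{-r-1})=O(n^{1-r})$. Together with (6.3), this gives
$$\mathbb E_v|p_v(f)-p_0(f)|=O(n^{(1-r)/2}).$$

*Step 3: many queries.* Fix the algorithm's random choices, and answer each query $f$ by $p_0(f)$. The queries then do not depend on $v$. By Markov's inequality and a union bound, all answers are also valid for $p_v$, except with probability $O(n^{2A+(1-r)/2})=O(n^{-1/2})$. So the algorithm behaves identically on $p_0$ and on a random $p_v$ with probability $1-o(1)$. This proves (ii). ∎
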